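\documentclass[10pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{THEOREM}[section]
\newtheorem{lemma}[theorem]{LEMMA}
\newtheorem{corollary}[theorem]{COROLLARY}
\newtheorem{prop}[theorem]{PROPOSITION}
\newcommand{\pf}{\noindent{\it Proof:} }
\newcommand{\bull}{\hfill $\Box$}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hg}[1]{\langle #1\rangle}

\begin{document}
\parskip 6pt

\title{Asymptotic completeness for Schr\"odinger operators in a quasi-periodic medium: the sharp decay condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{{\bf Abstract}}
We study decaying matrix perturbations of quasi-periodic Schr\"odinger operators on the half line, with general boundary conditions, in the continuum and on the lattice. For the usual analytic media with absolutely continuous spectrum, and for frequencies that are Diophantine with exponent $\tau$, we prove that there is no singular continuous spectrum if the perturbation has a finite moment of order $(\tau-1)/(\tau+1)$. For the subcritical almost Mathieu operator with Diophantine frequency we prove the converse. If the condition with exponent $\tau$ fails, there are arbitrarily small perturbations with this moment whose singular continuous spectrum is the whole essential spectrum. In particular, asymptotic completeness holds for all summable perturbations exactly when the frequency is badly approximable, and it can fail for short-range potentials.

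\section{Introduction}
Our subject is the matrix Schr\"odinger operator
\begin{equation}\label{1.1}
H\psi:=-\psi''+(W(x)+V(x))\psi,\qquad x\in(0,\infty),
\end{equation}
on functions with values in $\mathbf C^n$, with an arbitrary selfadjoint boundary condition,
\begin{equation}\label{1.2}
-B^\dagger\psi(0)+A^\dagger\psi'(0)=0,\qquad B^\dagger A=A^\dagger B,\quad A^\dagger A+B^\dagger B>0 .
\end{equation}
We treat at the same time its lattice version,
\begin{equation}\label{1.3}
(H\psi)(x):=\psi(x+1)+\psi(x-1)+(W(x)+V(x))\psi(x),\quad x\ge1,\qquad \psi(0)=0 ,
\end{equation}
where a boundary condition $\psi(0)=D\psi(1)$ can be absorbed in $V(1)$. The medium is quasi-periodic,
\begin{equation}\label{1.4}
W(x)=\mathrm{diag}\{w(\theta_1\pm x\alpha),\dots,w(\theta_n\pm x\alpha)\}.
\end{equation}
Here $w$ is real and continuous on the torus $\mathbf T^\nu$, $\alpha\in\mathbf R^\nu$, and the phases and signs are arbitrary. The perturbation $V$ is a selfadjoint $n\times n$ matrix function with
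\begin{equation}\label{1.5}
\int(1+|x|)^s\,\|V(x)\|\,dx<\infty
\end{equation}
for some $0\le s<1$. On the lattice, integrals in $x$ stand for sums.

The operator $H$ describes a star graph of $n$ quasi-periodic wires with an impurity. A scalar operator on the whole line becomes, after folding, the case $n=2$. Trace class theory shows that the wave operators exist and that their range is the absolutely continuous subspace. It says nothing about singular continuous spectrum. {\it Asymptotic completeness} means that this spectrum is absent as well, so that every state is a superposition of bound states and scattering states.

For $W=0$, Weder \cite{We} proved asymptotic completeness for every integrable $V$ and every boundary condition \eqref{1.2}. A first moment is assumed there only for Levinson's theorem. For scalar operators with $W=0$, Kiselev \cite{Ki} showed that singular continuous spectrum is absent when $V=O(1/x)$, and that it can occur under any slower bound. The proof in \cite{We} rests on a limiting absorption principle away from the one threshold $E=0$. A quasi-periodic medium typically has a Cantor spectrum, in which the thresholds are dense, and that method is not available.

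Kr\"uger \cite{Kr} studied the eigenvalues that a decaying perturbation creates in the gaps of a quasi-periodic operator. Damanik, Li, You and Zhou \cite{DLYZ} proved, on the lattice and in the almost reducible regime, that the essential spectrum stays purely absolutely continuous if $V$ has a finite {\it first} moment. They point out that summable perturbations might create singular spectrum. To our knowledge, the range between these two conditions has remained open.

In this paper we show that the answer depends on the arithmetic of $\alpha$. Throughout, $s\in[0,1)$ and $\tau\in[1,\infty)$ are related by
\begin{equation}\label{1.6}
\tau=\frac{1+s}{1-s},\qquad s=\frac{\tau-1}{\tau+1}.
\end{equation}
We prove asymptotic completeness under \eqref{1.5} when $\alpha$ is Diophantine with exponent $\tau$, for a class of media that includes the small analytic ones (Theorem \ref{t5.2} and Corollary \ref{c5.3}). We also prove that this cannot be improved. Let $h_\theta$ be the almost Mathieu operator on $\ell^2(\mathbf Z)$, with potential $2\lambda\cos2\pi(\theta+x\alpha)$, where $0<\lambda<1$ and $\alpha$ is Diophantine with some exponent. Theorem \ref{t8.2} states that, for every $\theta$,
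\begin{equation}\label{1.7}
\sigma_{\rm sc}(h_\theta+V)=\emptyset\ \text{ for all $V$ that satisfy \eqref{1.5}}\iff \inf_{q\ge1}q^\tau\dist(q\alpha,\mathbf Z)>0 .
\end{equation}
Thus the absence of singular continuous spectrum for all integrable potentials, proved in \cite{We} for $W=0$, survives for the golden mean and fails for almost every frequency. The necessity in \eqref{1.7} uses exponential lower bounds for the gaps. For this reason we prove it only for the almost Mathieu operator.

The sections are arranged as follows. Section 2 fixes the notation, and Section 3 lists the known results that we use. In Section 4 we estimate the Weyl functions and the transfer matrices. In Section 5 we prove asymptotic completeness. Section 6 describes the solutions near the edge of a gap. In Section 7 we create eigenvalues at the edges and we split them. Section 8 contains the construction of the singular continuous spectrum.

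\section{Notations and definitions}
The letters $C,c$ denote positive constants that may change from line to line. We write $a\asymp b$ if $cb\le a\le Cb$, and $a\sim b$ if $a/b\to1$. The open upper half-plane is $\mathbf C^+$.

Let $h_\theta$ be the scalar operator on the whole line, or on $\mathbf Z$, with potential $w(\theta+x\alpha)$. We say that $\alpha$ is {\it Diophantine with exponent $\tau$} if
\begin{equation}\label{2.1}
\inf_{k\in\mathbf Z^\nu\setminus0}|k|^\tau|k\cdot\alpha|>0\ \ \text{(continuum)},\qquad
\inf_{k\in\mathbf Z^\nu\setminus0}|k|^\tau\dist(k\cdot\alpha,\mathbf Z)>0\ \ \text{(lattice)}.
\end{equation}
The frequency is always assumed to be Diophantine with some exponent. We denote by $\Sigma$ the spectrum of $h_\theta$, by $N$ the integrated density of states and by $L$ the Lyapunov exponent. They do not depend on $\theta$, or on the sign of $\alpha$.

A {\it gap} is a component $G$ of $\mathbf R\setminus\Sigma$. By gap labelling \cite{JM,DS}, $N=k\cdot\alpha$ on $G$ for a unique $k\in\mathbf Z^\nu$ (modulo $1$ on the lattice). Unbounded gaps have label $0$, and bounded gaps are determined by their labels. We call $\hg G:=1+|k|$ the {\it height} of $G$. There are $O(R^\nu)$ gaps of height at most $R$.

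A bounded open interval $I$ is {\it regular} if $L=0$ on $\Sigma\cap I$ and there are $c_1,c_2,b_1>0$ such that
\begin{equation}\label{2.2}
|G\cap I|\le Ce^{-2c_1\hg G},\qquad \dist(G,G')\ge c_2\hg G^{-b_1},
\end{equation}
for all distinct gaps $G,G'$ that meet $I$ and have $\hg{G'}\le\hg G$. The second inequality follows from \eqref{2.1} if $N$ is H\"older continuous on $I$.

For a solution $u$ we write $\mathbf u(x)=(u(x),u'(x))$ in the continuum and $\mathbf u(x)=(u(x),u(x-1))$ on the lattice. The transfer matrix $T(x_2,x_1;E)$ of $Hu=Eu$ maps $\mathbf u(x_1)$ to $\mathbf u(x_2)$. We omit $x_1$ when it is the initial point. For real $E$ the Wronskian form is preserved, so $\|T^{-1}\|=\|T\|$.

For real scalar lattice solutions we put $[u;\tilde u](x):=\det(\mathbf u(x),\tilde{\mathbf u}(x))$. If $u,\tilde u$ belong to the energies $E,\tilde E$ and to the perturbations $V,\tilde V$, Green's identity is
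\begin{equation}\label{2.3}
[u;\tilde u](x+1)-[u;\tilde u](x)=\bigl(E-\tilde E-V(x)+\tilde V(x)\bigr)u(x)\tilde u(x).
\end{equation}

\section{Preliminary results}
For $z=E+iy\in\mathbf C^+$ let $u_\pm$ solve $h_\theta u=zu$ and be square integrable at $\pm\infty$. In the continuum we put $m_\pm=\pm u_\pm'(0)/u_\pm(0)$, and on the lattice $m_\pm=\mp u_\pm(1)/u_\pm(0)$. These functions map $\mathbf C^+$ analytically into itself and are continuous in $(\theta,z)$. By Kotani's theorem \cite{Ko,Si}, for almost every $\theta$,
\begin{equation}\label{3.1}
m_+(t+i0)=-\overline{m_-(t+i0)}\quad\text{for almost every $t$ with } L(t)=0 .
\end{equation}
We define
\[
\Omega(z):=\sup\frac{1+|m_+(z)|^2}{\im m_+(z)},
\]
where the supremum is over $\theta$ and over the two frequencies $\pm\alpha$. The diagonal Green function is $-1/(m_++m_-)$. Averaging its imaginary part over $\theta$ gives
\begin{equation}\label{3.2}
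\frac{N(E+y)-N(E-y)}{2y}\le\int\frac{y\,dN(t)}{|t-z|^2}\le\Omega(z).
\end{equation}
On the lattice we also use the Thouless formula, $L(z)=\int\log|t-z|\,dN(t)$.

Every bounded open interval is regular in the following cases.
\begin{enumerate}
\item In the continuum, if $w=0$ or $\nu=1$. Only finitely many gaps then meet $I$.
\item If $w$ is analytic in a strip and is small there, in terms of the strip and of $\alpha$. The vanishing of $L$ is proved in \cite{El,HA}. The bounds \eqref{2.2} are proved in \cite{DG,DGL} for the continuum. On the lattice they follow from \cite[Theorem 1.2]{LYZZ} and from the H\"older continuity of $N$ \cite{HA}.
\item For the almost Mathieu operator with $0<\lambda<1$. Here $L=0$ on $\Sigma$ \cite{BJ}, $N$ is H\"older continuous \cite{AJ}, and for every $k\ne0$ there is a gap $G_k$ with label $k$, which by \cite[Theorem 1.1]{LYZZ} satisfies
\begin{equation}\label{3.3}
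c\,e^{-C|k|}\le|G_k|\le Ce^{-c|k|}.
\end{equation}
\end{enumerate}
In the third case the equation is reducible at every endpoint $E$ of a gap \cite{AJ,LYZZ}. That is, there are $\beta\in\mathbf R$ and an analytic $Z:\mathbf R/2\mathbf Z\to SL(2,\mathbf R)$ with
\begin{equation}\label{3.4}
Z(\theta+\alpha)^{-1}\begin{pmatrix}E-w(\theta)&-1\\1&0\end{pmatrix}Z(\theta)=\pm\begin{pmatrix}1&\beta\\0&1\end{pmatrix}.
\end{equation}

The operator \eqref{1.1} is defined by its quadratic form, as in \cite[Section 4]{We}. Let $\varphi(x,E)$ be the $n\times n$ solution with $\varphi(0)=A$, $\varphi'(0)=B$, or with $\varphi(0)=0$, $\varphi(1)=I_n$ on the lattice. By Weyl--Titchmarsh theory \cite{Wd}, and by the spectral theorem for block Jacobi matrices, there is a positive matrix measure $\rho$ such that $\psi\mapsto\int\varphi(x,\cdot)^\dagger\psi(x)\,dx$ is unitary onto $L^2(\rho)$ and diagonalizes $H$. The spectral type of $H$ is that of $\mu:=\mathrm{Tr}\,\rho$. By Weyl's theorem the spectrum outside $\Sigma$ is discrete.

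\section{The Weyl functions and the transfer matrices}
In this section $I$ is regular and $I'\subset I$ is a compact interval. We consider only the gaps that meet $I$.

\subsection{The case of zero perturbation}
We put $r_G:=\varepsilon e^{-c_1\hg G}$, where $0<\varepsilon<1$ is so small that
\begin{equation}\label{4.1}
\varepsilon e^{-c_1R}\le\tfrac12c_2(2R^2)^{-b_1},\qquad R\ge1 .
\end{equation}
A gap is {\it resonant} for $z$ if $\dist(z,G)<r_G$. The next lemma shows that only the highest resonant gap matters. The use of the exponential Herglotz representation for reflectionless operators goes back to Craig \cite{Cr}, and the first step is the homogeneity argument of \cite{DGL}.

\begin{lemma}\label{l4.1}
Let $z=E+iy$ with $E\in\Sigma\cap I'$ and $0<y\le1$. If no gap is resonant, then $\Omega(z)\le C$. If $G$ is the highest resonant gap, then
\begin{equation}\label{4.2}
\Omega(z)\le Ce^{-c_1\hg G/4}\dist(z,G)^{-1/2}.
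\end{equation}
\end{lemma}
\pf By continuity we may assume that $y$ is small and that \eqref{3.1} holds. By \eqref{2.2}, at most one gap of height below $(c_2/3y)^{1/b_1}$ meets $[E-y,E+y]$, and it lies on one side of $E$. The other gaps cover a part of $I$ of length at most $y/2$. Hence the harmonic measure of $\Sigma\cap I$ at $z$ is at least $1/4\pi$.

Let $M$ be a real M\"obius transformation of determinant one. The function $\Phi_M:=M(m_+)-M(-m_-)$ maps $\mathbf C^+$ analytically into itself. By \eqref{3.1} its argument is $\pi/2$ almost everywhere on $\Sigma\cap I$. The argument is the Poisson integral of its boundary values. Therefore $|\Phi_M(z)|\le C\im\Phi_M(z)$, with an absolute constant.

Choose $M$ so that the images of $m_+(z)$ and $-\overline{m_-(z)}$ have equal imaginary parts. The last inequality then bounds the hyperbolic distance between these two points. Consequently, for every $M$,
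\[
\im M(m_+(z))\ge c\im\Phi_M(z)\ge c|\Phi_M(z)| .
\]
We take $M(m)=m$ and $M(m)=-1/m$. In both cases $|\Phi_M(i)|\ge c$, and
\[
\log\frac{|\Phi_M(z)|}{|\Phi_M(i)|}=\int\re\Bigl(\frac1{t-z}-\frac t{1+t^2}\Bigr)\Bigl(\frac{\arg\Phi_M(t+i0)}\pi-\frac12\Bigr)dt .
\]
The integral over $\mathbf R\setminus I$ is bounded. Adding the two resulting bounds for $1/\im M(m_+)$, we obtain
\begin{equation}\label{4.3}
\Omega(z)\le C\exp\Bigl(\frac12\int_{I\setminus\Sigma}\frac{dt}{|t-z|}\Bigr)\le C\prod_G\Bigl(1+\frac{2|G\cap I|}{\dist(z,G)}\Bigr)^{1/2}.
\end{equation}

The nonresonant gaps contribute a bounded factor, since $\sum|G\cap I|/r_G<\infty$. There are finitely many resonant gaps. Let $R_1\le\dots\le R_l$ be their heights and $d_1,\dots,d_l$ their distances to $z$. By \eqref{2.2}, $d_j+d_{j+1}\ge c_2R_{j+1}^{-b_1}$. Then \eqref{4.1} gives first $d_j\ge\frac12c_2R_{j+1}^{-b_1}$, and next $R_{j+1}\ge2R_j^2$. Hence the first $l-1$ resonant factors have product at most $R_l^{\,C}$. The last factor is at most $C(r_G/d_l)^{1/2}$. This proves \eqref{4.2}. \bull

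Since $\dist(z,G)\ge y$, the lemma and \eqref{3.2} imply that
\begin{equation}\label{4.4}
\Omega(E+iy)\le Cy^{-1/2},\qquad N(E+y)-N(E-y)\le Cy^{1/2},
\end{equation}
for $E\in\Sigma\cap I'$ and $0<y\le1$.

\begin{corollary}\label{c4.2}
Suppose that \eqref{2.1} holds. If $E\in I'$ is an endpoint of $G$, then $\Omega(E+ir_G)\le C\hg G^\tau$.
\end{corollary}
\pf A gap $G'$ that is resonant for $E+ir_G$ has $r_{G'}>r_G$, so it is lower than $G$. By \eqref{2.1} the values of $N$ on $G$ and $G'$ differ by at least $c\hg G^{-\tau}$. By \eqref{4.4}, $\dist(E,G')\ge c\hg G^{-2\tau}$. Now apply Lemma \ref{l4.1}. \bull

\subsection{The case of integrable perturbation}
\begin{lemma}\label{l4.3}
Let $E\in\mathbf R$, $y>0$ and $\Omega=\Omega(E+iy)$. For $x_1\le x_2$,
\begin{equation}\label{4.5}
\|T(x_2,x_1;E)\|\le\Omega\exp\Bigl(C\,\Omega\int_{x_1}^{x_2}(y+\|V(x)\|)\,dx\Bigr).
\end{equation}
\end{lemma}
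\pf Split a solution into the real and imaginary parts of its components. For each such part $u$, let $m(x)$ be the Weyl function at $z=E+iy$ of the corresponding entry of $W$. That is, $m=u_+'/u_+$ in the continuum and $m(x)=-u_+(x)/u_+(x-1)$ on the lattice. Put $D=u'-mu$, respectively $D=u(x)+m(x)u(x-1)$. Let $\mathcal Q(x)$ be the sum of the quantities $|D|^2/\im m$. Each of them is a quadratic form of determinant one and trace at most $\Omega$. Hence $\Omega^{-1}|\mathbf u|^2\le\mathcal Q\le\Omega|\mathbf u|^2$, where $\mathbf u$ is the full vector.

In the continuum the Riccati equation $m'=W-z-m^2$ gives
\[
D'=-mD+iyu+j,\qquad (\im m)'=-y-2\re m\,\im m,
\]
where $j$ is the corresponding part of the term with $V$. The terms with $\re m$ cancel in $\mathcal Q'$. Since $|u|\le|D|/\im m$, we get $\mathcal Q'\le C\Omega(y+\|V\|)\mathcal Q$.

On the lattice $-1/m(x)=m(x+1)+z-W(x)$. If $V(x)=0$ this gives
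\[
\frac{|u(x+1)+(m(x+1)+iy)u(x)|^2}{\im m(x+1)+y}=\frac{|D(x)|^2}{\im m(x)},
\]
and hence $\mathcal Q(x+1)\le(1+y\Omega)\mathcal Q(x)$. The term with $V(x)$ adds at most $\Omega\|V(x)\|\mathcal Q(x)^{1/2}$ to $\mathcal Q(x+1)^{1/2}$. In both cases \eqref{4.5} follows. \bull

The parameter $y$ in \eqref{4.5} is free. We choose it differently on each scale.

\begin{prop}\label{p4.4}
Suppose that \eqref{1.5} and \eqref{2.1} hold. If $E\in I'$ is an endpoint of a gap $G$ of height $R$, then
\[
\sup\{\|T(x;E)\|:x\le e^{c_1R/2}\}=e^{o(R)},\qquad R\to\infty .
\]
\end{prop}
\pf Let $a_j:=2^{-j}+\int_{2^j}^{2^{j+1}}x^s\|V\|\,dx$, so that $a_j\to0$. For large $j$ we use \eqref{4.4} and \eqref{4.5} with $y=a_j2^{-j(1+s)}$. On any subinterval of $[2^j,2^{j+1}]$ this gives
\[
\log\|T\|\le Cj+Ca_j^{1/2}\,2^{j(1-s)/2}.
\]
Summing over $j$, we find $\log\|T(x;E)\|=o(x^{(1-s)/2})$, uniformly for $E\in\Sigma\cap I'$. By \eqref{1.6} this is $o(R)$ for $x\le x_1:=\lceil R^{1+\tau}\rceil$.

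Beyond $x_1$ we take $y=r_G$ and use Corollary \ref{c4.2}:
\[
\log\|T(x,x_1;E)\|\le C\log R+CR^\tau\Bigl(r_Ge^{c_1R/2}+x_1^{-s}\int_{x_1}^\infty x^s\|V\|\,dx\Bigr).
\]
This is $o(R)$ too, because $\tau-s(1+\tau)=1$. \bull

\section{The continuous spectrum and the wave operators}
We first give a matrix form of a familiar bound for spectral measures.

\begin{lemma}\label{l5.1}
Let $V$ be integrable, let $E$ lie in a bounded set, and let $X\ge2$ be an integer. Put $K:=\sup_{x\le X}\|T(x;E)\|$. Then
\[
\mu\{E':|E'-E|\le cK^{-6}X^{-1}\}\le CK^6X^{-1}.
\]
\end{lemma}
\pf Let $\mathcal G(E'):=\int_0^X\varphi(x,E')^\dagger\varphi(x,E)\,dx$. For a unit vector $a\in\mathbf C^n$, the solution $u=\varphi(\cdot,E)a$ has $|\mathbf u(x)|\ge c/K$ for $x\le X$. In the continuum, on every unit interval, $\sup|\mathbf u|^2\le C\int|u|^2$, since the potential is uniformly locally integrable. So in both settings $\mathcal G(E)\ge cXK^{-2}$.

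If $XK^2|E'-E|\le1$, variation of constants gives $\|T(x;E')-T(x;E)\|\le CXK^3|E'-E|$ for $x\le X$. Hence $\|\mathcal G(E')-\mathcal G(E)\|\le CX^2K^4|E'-E|$. It follows that the smallest singular value of $\mathcal G(E')$ is at least $cXK^{-2}$ on the interval in the statement. The lemma is now a consequence of Parseval's identity,
\[
\int\mathrm{Tr}\,\bigl(\mathcal G(E')^\dagger d\rho(E')\,\mathcal G(E')\bigr)=\mathrm{Tr}\,\mathcal G(E)\le CXK^2 .
\]
\bull

The Borel--Cantelli scheme in the next proof follows Avila \cite{Av}.

\begin{theorem}\label{t5.2}
Let $I$ be regular, and let $H$ be given by \eqref{1.1}, \eqref{1.2} or by \eqref{1.3}.
\begin{enumerate}
\item[(a)] There is a set $\mathcal E$ of Hausdorff dimension zero, independent of $V$, such that for every integrable $V$ and every $E\in(\Sigma\cap I)\setminus\mathcal E$ all solutions of $Hu=Eu$ are bounded. The measure $\mu$ is absolutely continuous on $(\Sigma\cap I)\setminus\mathcal E$.
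\item[(b)] Suppose that $\alpha$ is Diophantine with exponent $\tau$, and that $V$ satisfies \eqref{1.5} with $s=(\tau-1)/(\tau+1)$. Then $H$ has no singular continuous spectrum in $I$, and every eigenvalue in $\Sigma\cap I$ is an endpoint of a gap.
\end{enumerate}
\end{theorem}
\pf Let $\mathcal E_0$ be the set of $E\in\Sigma\cap I$ with $\dist(E,G)<r_G$ for infinitely many gaps $G$. Let $\mathcal E$ be its union with the countable set of endpoints. As $\sum r_G^t<\infty$ for every $t>0$, the dimension of $\mathcal E$ is zero.

If $E\in(\Sigma\cap I)\setminus\mathcal E$, Lemma \ref{l4.1} shows that $\Omega(E+iy)$ is bounded as $y\downarrow0$. Letting $y\downarrow0$ in \eqref{4.5}, we see that $T(x;E)$ is bounded. By Lemma \ref{l5.1}, $\mu([E-y,E+y])=O(y)$. The singular part of $\mu$ gives no weight to the set of such points. This proves (a).

For (b), apply Lemma \ref{l5.1} at an endpoint $E\in I'$ of a gap $G$ of large height $R$, with $X=\lfloor e^{c_1R/2}\rfloor$. By Proposition \ref{p4.4}, $r_G\le cK^{-6}X^{-1}$ and
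\[
\mu([E-r_G,E+r_G])\le e^{-c_1R/4}.
\]
These bounds are summable over the gaps. Since $I'$ is arbitrary, the Borel--Cantelli lemma gives $\mu(\mathcal E_0)=0$. \bull

Let $H_0$ be the operator with $V=0$, and let $P_{\rm ac}(H_0)$ be the projector onto its absolutely continuous subspace.

\begin{corollary}\label{c5.3}
Suppose that every bounded open interval is regular, as in the three cases of Section 3. Under the assumptions of Theorem \ref{t5.2}(b), the wave operators
$\mathop{\text{\rm s-lim}}_{t\to\pm\infty}e^{itH}e^{-itH_0}P_{\rm ac}(H_0)$
exist, and their range is the orthogonal complement of the eigenvectors of $H$.
\end{corollary}
\pf The difference of the resolvents is trace class. This is clear on the lattice. In the continuum both resolvents map $L^2$ boundedly into $L^\infty$, so their products with $|V|^{1/2}$ are Hilbert--Schmidt, as in \cite[Lemma 9.1]{We}. Hence the wave operators exist and their range is the absolutely continuous subspace \cite{Ya}. Theorem \ref{t5.2} gives the rest. \bull

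\section{The edges of the gaps}
From now on $h_\theta$ is the almost Mathieu operator with $0<\lambda<1$, and solutions are real. An {\it edge} is the right endpoint of a bounded gap. Given an edge $E$, we study
\begin{equation}\label{6.1}
(h_\theta+v-E)u=0
\end{equation}
for small $v$. A positive $v$ moves the gap onto $E$ and so acts as a barrier. We state the results for $x\to+\infty$. They hold on the other side by reflection.

\subsection{The decay of the solutions}
The following estimate depends only on the length of the gap. Its proof is a weighted form of the argument of Barbaroux, Combes and Hislop \cite{BCH}.

\begin{lemma}\label{l6.1}
Suppose that $(E-\Gamma,E)$ does not meet $\Sigma$, where $0<\Gamma\le1$.
\begin{enumerate}
\item[(a)] $L(E-h^2)\ge c\,\Gamma^{1/2}h$ for $0<h\le\Gamma^{1/2}/2$.
\item[(b)] Let $1<\gamma<2$, $v(x)=\min(|x|^{-\gamma},\Gamma/4)$ and $Y\ge2$. There is a nonzero solution $f$ of \eqref{6.1} with $\sum_{x\ge Y}f(x)^2\le C(Y/\Gamma)^C|\mathbf f(Y)|^2$, where $C$ depends only on $\gamma$.
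\end{enumerate}
\end{lemma}
\pf Assume first that $0<\inf v\le\sup v\le\Gamma/4$ and $1/4\le v(x+1)/v(x)\le4$. Let $F$ be bounded and real, with $|F(x+1)-F(x)|^2\le c_0\Gamma v(x)$. We claim that, if the absolute constant $c_0$ is small,
\begin{equation}\label{6.2}
\|v^{1/2}e^Fu\|\le C\|v^{-1/2}e^F(h_\theta+v-E)u\|,\qquad u\in\ell^2(\mathbf Z).
\end{equation}
Write $e^Fu=p_++p_-$, where $p_\pm$ are the spectral components for $h_\theta$ above and below the gap. Put $\mathcal N^2=\|v^{1/2}p_+\|^2+\Gamma\|p_-\|^2$. Then
\[
\re\bigl(p_+-p_-,(h_\theta+v-E)(p_++p_-)\bigr)\ge\Gamma\|p_-\|^2+(p_+,vp_+)-(p_-,vp_-)\ge\tfrac34\mathcal N^2 .
\]
We have $e^Fh_\theta e^{-F}=h_\theta+D_1+D_2$. Here $D_1$ is symmetric with entries $\cosh(F(x+1)-F(x))-1$, and $D_2$ is antisymmetric with entries $\pm\sinh(F(x+1)-F(x))$. The contribution of $D_1$ to the left-hand side is $O(c_0\mathcal N^2)$. Only the mixed terms of $D_2$ contribute, and they give at most $2\|D_2p_+\|\|p_-\|\le Cc_0^{1/2}\mathcal N^2$. Since $\|v^{1/2}(p_+\pm p_-)\|\le2\mathcal N$, \eqref{6.2} follows.

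Apply \eqref{6.2} to the restriction to $x\ge Y$ of a solution $f$ that is square summable at $+\infty$. Take $F(x)=\sum_{Y\le j<x}(c_0\Gamma v(j))^{1/2}$, first cut off at a finite level and then without the cutoff. We obtain
\begin{equation}\label{6.3}
\sum_{x\ge Y}v(x)e^{2F(x)}f(x)^2\le C|\mathbf f(Y)|^2/v(Y).
\end{equation}
For $v=h^2$ this proves (a).

For (b), a square summable solution exists when $v$ is replaced by $\max(v,\epsilon)$, since $E-\epsilon\notin\Sigma$. Normalize it by $|\mathbf f(Y)|=1$ and let $\epsilon\downarrow0$ along a subsequence. The limit satisfies \eqref{6.3}. If $C_1=C_1(\gamma)$ is large and $x\ge(2Y/\Gamma)^{C_1}$, then $F(x)\ge cx^{(2-\gamma)/4}$ and $ve^{2F}\ge c$. For smaller $x$ we have $v\ge c(\Gamma/Y)^C$. This proves (b). \bull

\subsection{The effective equation}
We now average the equation at a fixed edge, in the manner of Moser and P\"oschel \cite{MP}; see also \cite{Kr}. Constants may depend on the edge. Put $Z_x=(\pm1)^xZ(\theta+x\alpha)$, with the sign in \eqref{3.4}. The first column of $Z_x$ is $(U(x),U(x-1))$, where $U$ is a bounded solution for $v=0$. After multiplying $Z$ by a constant diagonal matrix, we may assume that $U^2$ has mean value one.

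\begin{lemma}\label{l6.2}
We have $\beta>0$. Put $\kappa=\kappa(E):=\beta^{1/2}$, and for $h>0$ define coordinates $\xi$ by
\begin{equation}\label{6.4}
\mathbf u(x)=Z_x\,\mathrm{diag}\{1,h/\kappa\}\,\xi(x).
\end{equation}
Suppose that $h\to0$ and that $v/h^2\to b$ uniformly on an interval of $\lfloor t/h\rfloor$ sites. Then the transfer matrix of $\xi$ across this interval tends to
\begin{equation}\label{6.5}
\exp\Bigl(\kappa t\begin{pmatrix}0&1\\b&0\end{pmatrix}\Bigr),
\end{equation}
uniformly in the position of the interval and for bounded $t,b$. If the initial value of $\xi$ converges, then $h\sum u(x)^2$ over the interval tends to the integral of $\xi_1^2$ along the limit flow.
\end{lemma}
\pf Use first $\mathrm{diag}\{1,h\}$ in \eqref{6.4}. The second row of $Z_{x+1}^{-1}$ is $(-U(x),U(x+1))$. Hence, by \eqref{3.4},
\[
\xi(x+1)=\Bigl(I+h\begin{pmatrix}0&\beta\\h^{-2}v(x)U(x)^2&0\end{pmatrix}+O(h^2)\Bigr)\xi(x).
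\]
The averages of $U^2$ over $J$ consecutive sites tend to one uniformly as $J\to\infty$. Group the factors in blocks of $J$, let $h\to0$, and then let $J\to\infty$. The product tends to $\exp\bigl(t\bigl(\begin{smallmatrix}0&\beta\\b&0\end{smallmatrix}\bigr)\bigr)$.

If $\beta\le0$ and $b=1$, this matrix is $O(1+t)$. That would give $L(E-h^2)=o(h)$, contrary to Lemma \ref{l6.1}(a). So $\beta>0$, and rescaling gives \eqref{6.5}. The last statement follows from $u=U\xi_1+O(h|\xi|)$ by the same averaging. \bull

Suppose now that on some interval
\begin{equation}\label{6.6}
v(x)=h_x^2,\qquad0<h_x\le\epsilon,\qquad|h_{x+1}^{-1}-h_x^{-1}|\le\epsilon .
\end{equation}
We use \eqref{6.4} with $h=h_x$ at the site $x$. We write $\xi=\xi^+(1,1)+\xi^-(1,-1)$ and $S(x,x')=\sum_{x\le j<x'}h_j$.

\begin{lemma}\label{l6.3}
For every $\epsilon'>0$ the following holds if $\epsilon$ is small enough. Let $x\le x'$, $S=S(x,x')$, and let a nonzero solution have $|\xi^-(x)|\le|\xi^+(x)|$. Then
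\[
\Bigl|\frac{\xi^-(x')}{\xi^+(x')}\Bigr|\le e^{-2\kappa S}\Bigl|\frac{\xi^-(x)}{\xi^+(x)}\Bigr|+\epsilon',\qquad
\Bigl|\log\Bigl|\frac{\xi^+(x')}{\xi^+(x)}\Bigr|-\kappa S\Bigr|\le\epsilon'(1+S).
\]
The same holds with $\xi^+,\xi^-$ interchanged and with the roles of $x,x'$ interchanged.
\end{lemma}
\pf Cut the interval into blocks on which $t=\sum h_j$ lies between $1$ and $2$, and one last block with $t\le1$. On each block $h_j$ is constant up to a factor $1+O(\epsilon)$. By Lemma \ref{l6.2}, a block acts on $(\xi^+,\xi^-)$ as $\mathrm{diag}\{e^{\kappa t},e^{-\kappa t}\}+o(1)$ when $\epsilon\to0$. The statement follows by induction over the blocks. \bull

We call a solution {\it growing} on an interval if $|\xi^-|\le|\xi^+|/2$ there, and {\it decaying} if $|\xi^+|\le|\xi^-|/2$ there. In both cases $|\mathbf u|\asymp|\xi|$. Fix $\epsilon'=\min(1/8,\kappa/2)$ and a corresponding $\epsilon\le\kappa/2$. A solution with $|\xi^-|\le|\xi^+|/4$ at the left end is then growing. One with $|\xi^+|\le|\xi^-|/4$ at the right end is decaying. If $f$ is decaying and $g$ is growing, then, with sums restricted to the interval,
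\begin{equation}\label{6.7}
|[f;g]|\asymp h_x|\mathbf f(x)||\mathbf g(x)|,\quad\ \sum_{j\ge x}f(j)^2\le\frac{C|\mathbf f(x)|^2}{h_x},\quad\ \sum_{j\le x}g(j)^2\le\frac{C|\mathbf g(x)|^2}{h_x}.
\end{equation}
The first relation follows from \eqref{6.4}. The others follow from Lemma \ref{l6.3} and from $h_j^{-1}\le h_x^{-1}+\epsilon|j-x|$.

For example, $v=x^{-\gamma}$ with $0<\gamma<2$ satisfies \eqref{6.6} for large $x$, with $\epsilon$ as small as we like. Letting the right end tend to infinity, we obtain a decaying solution $f$ on a half line. It is the unique square summable solution up to a factor, and
\begin{equation}\label{6.8}
\log|\mathb f(x)|\sim-\kappa(E)\,x^{1-\gamma/2}/(1-\gamma/2).
\end{equation}

\begin{lemma}\label{l6.4}
The number $\kappa(E)$ tends to zero as the height of the gap tends to infinity. For each edge $E$ there is $c>0$ such that $N(E+t)-N(E)\ge c\sqrt t$ for small $t>0$.
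\end{lemma}
\pf The function $L$ is positive and harmonic off $\Sigma$. Harnack's inequality in a slit disc gives $L(E-y)\asymp L(E+iy)$ for small $y$, with absolute constants. For small $y$ the gap $G$ of $E$ is resonant for $E+iy$. So \eqref{3.2} and \eqref{4.2} give
\[
L(E+iy)\le\int_0^y\Omega(E+it)\,dt\le Ce^{-c_1\hg G/4}\sqrt y ,
\]
with $C$ independent of the edge. By Lemma \ref{l6.3}, $\kappa(E)\le\liminf_{h\downarrow0}L(E-h^2)/h$. This proves the first statement.

Put $N_E(t)=N(E+t)-N(E-t)$. By Lemma \ref{l6.1}(a) and the Thouless formula,
\[
c\sqrt y\le L(E+iy)=\int_0^\infty\frac{y^2N_E(t)}{t(t^2+y^2)}\,dt .
\]
By \eqref{4.4}, the ranges $t<y/M$ and $t>My$ contribute at most $C\sqrt{y/M}$. For a large fixed $M$ it follows that $N_E(My)\ge c\sqrt y$. Finally, $N(E-t)=N(E)$ for small $t$. \bull

\section{Eigenvalues at the edges}
Fix $\theta$, and fix $\gamma$ with $1+s<\gamma<2$. We measure perturbations in the norm
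\[
\|V\|_*:=\sum_{x\ge0}(1+x)^s\sup_{|j|\ge x}|V(j)| .
\]
If it is finite, then \eqref{1.5} holds and $V(x)=o(|x|^{-1-s})$. Let $\mu_V$ be the sum of the spectral measures of $h_\theta+V$ for the sites $0$ and $1$. We normalize eigenfunctions by $\psi_E(0)^2+\psi_E(1)^2=1$, so that $\mu_V(\{E\})=\|\psi_E\|^{-2}$.

A pair $(V,\Lambda)$ is {\it admissible} if $V$ is real, $V(x)=|x|^{-\gamma}$ for large $|x|$, and $\Lambda$ is a finite set of edges with distinct values of $\kappa$, all of which are eigenvalues of $h_\theta+V$. We fix such a pair.

\subsection{The tuning of the eigenvalues}
By \eqref{6.8} the sequences $\psi_E^2$, $E\in\Lambda$, decay at different rates. So they are linearly independent, and there are finitely supported real $\chi_E$ with $\sum_x\chi_E\psi_{E'}^2=\delta_{EE'}$. Fix $x_0$ so large that the $\chi_E$ are supported in $|x|<x_0$, and that Lemma \ref{l6.3} applies on $|x|\ge x_0$ for every $E\in\Lambda$. Let $g_E$ be the growing solution with $\xi^-(x_0)=0$ and $[\psi_E;g_E]=1$.

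Add $\chi=\sum t_E\chi_E$ to $V$, and let $l_E$ be the solution that equals $\psi_E$ for $x\le-x_0$. By \eqref{2.3},
\[
[\psi_E;l_E](x_0)=\sum_x\chi\,\psi_E\,l_E=t_E+O(|t|^2).
\]
The implicit function theorem now gives the following statement, which we call {\it tuning}. Change the potential on $|x|\ge x_0$. Suppose that for each $E\in\Lambda$ there are solutions, square summable at $+\infty$ and at $-\infty$, whose directions at $x_0$ and at $1-x_0$, respectively, are close to those of $\psi_E$. Then there is a unique small $t=(t_E)$ for which all $E\in\Lambda$ are eigenvalues again. It depends continuously on these directions, and it tends to zero when they tend to those of $\psi_E$.

\subsection{The wells}
Let $E_0$ be an edge with $\kappa(E_0)\ne\kappa(E)$ for all $E\in\Lambda\setminus\{E_0\}$. Let $X\to\infty$ and $h:=X^{-\gamma/2}$. To insert a {\it well} means to replace the potential by $-h^2\cot^2\vartheta$ on $X\le x<X+\lfloor\ell/h\rfloor$.

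Consider a solution at an edge $E$ with $\xi=(1,-1)+o(1)$ at the right end of the well. By \eqref{6.5} with $b=-\cot^2\vartheta$, it has at $X$
\begin{equation}\label{7.1}
\xi^-=\frac{\sin(2\vartheta-\phi)}{\sin2\vartheta}+o(1),\qquad\xi^+=\frac{\sin\phi}{\sin2\vartheta}+o(1),\qquad\phi=\kappa(E)\,\ell\cot\vartheta .
\end{equation}
Choose $0<\vartheta_0<\pi/4$ with $2\vartheta_0|1-\kappa(E)/\kappa(E_0)|<\pi$ for all $E\in\Lambda$. Define $\ell$ by $\kappa(E_0)\ell\cot\vartheta_0=2\vartheta_0$. We let $\vartheta$ vary in a compact interval $\Theta$ centered at $\vartheta_0$, so small that the limits in \eqref{7.1} have the following properties. For $E_0$ we have $|\xi^-|<|\xi^+|/4$, and $\xi^-$ vanishes only at $\vartheta_0$, where it changes sign. For $E\in\Lambda\setminus\{E_0\}$, $\xi^-$ does not vanish.

The well then has little effect on the energies $E\in\Lambda\setminus\{E_0\}$. Indeed, let $f$ be a solution without the well, decaying on $[x_0,2X]$, with $[f;g_E]=1$ and
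\begin{equation}\label{7.2}
\sum_{j\ge x}f(j)^2\le C|\mathbf f(x)|^2/h_x,\qquad x_0\le x\le2X .
\end{equation}
The potential beyond $2X$ may differ from $V$. By Lemma \ref{l6.3}, $\xi^+/\xi^-=o(1)$ for $f$ on the well, and $\xi^-/\xi^+=o(1)$ for $g_E$ at $X$.

Continue $f$ from the right through the well. By \eqref{7.1} the continuation has $|\xi^+(X)|\le C|\xi^-(X)|$. Hence a bounded multiple $\tilde f$ of it equals $f+\eta g_E$ on $[x_0,X]$, where $|\eta||\mathbf g_E(X)|\le C|\mathbf f(X)|$. By \eqref{6.7} and \eqref{7.2}, uniformly for $\vartheta\in\Theta$,
\begin{equation}\label{7.3}
\eta\to0,\qquad\sum_{x\ge x_0}(\tilde f-f)^2\le C|\mathbf f(X)|^2/h\to0 .
\end{equation}

\begin{lemma}\label{l7.1}
Let $E_0$ be an edge with $\kappa(E_0)\notin\kappa(\Lambda)$. There is a sequence of admissible pairs $(V',\Lambda\cup\{E_0\})$ along which $\|V'-V\|_*\to0$ and $\mu_{V'}(\{E\})\to\mu_V(\{E\})$ for $E\in\Lambda$.
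\end{lemma}
\pf We may assume that $E_0$ is not an eigenvalue. Insert the well and tune. By \eqref{7.3} with $f=\psi_E$, this is possible for all $\vartheta\in\Theta$. Moreover $t(\vartheta)$ is continuous and tends to zero, and the new eigenfunctions tend to the $\psi_E$ in $\ell^2$. The well changes $V$ by $O(X^{1+s-\gamma})$ in the norm $\|\cdot\|_*$.

At the energy $E_0$, take the solution that is square summable at $-\infty$. For $t=0$ it has a nonzero component along a growing solution, and this persists for small $t$. So it has $\xi^-/\xi^+=o(1)$ at $X$. By \eqref{7.1}, its Wronskian with the solution that is square summable at $+\infty$ changes sign on $\Theta$. At a zero, $E_0$ is an eigenvalue. \bull

\subsection{The splitting of an eigenvalue}
The failure of the Diophantine condition enters only in the next lemma. It provides a gap so close to $E_0$ that a barrier of small norm compensates for its exponentially small length.

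\begin{lemma}\label{l7.2}
Suppose that $\inf_{q\ge1}q^\tau\dist(q\alpha,\mathbf Z)=0$, and let $E_0\in\Lambda$. There is a sequence of admissible pairs $(V',\Lambda\cup\{E_*\})$, with $E_*\notin\Lambda$, along which $\|V'-V\|_*\to0$, $E_*\to E_0$,
\[
\mu_{V'}(\{E_0\})\to\tfrac13\mu_V(\{E_0\}),\qquad\mu_{V'}(\{E_*\})\to\tfrac23\mu_V(\{E_0\}),
\]
and $\mu_{V'}(\{E\})\to\mu_V(\{E\})$ for the other $E\in\Lambda$.
\end{lemma}
\pf Let $q\to\infty$ along a sequence with $q^\tau\delta\to0$, where $\delta=\dist(q\alpha,\mathbf Z)$. Constants may depend on $(V,\Lambda)$, but not on $q$.

{\it Step 1: the new edge.} Let $k$ be the label of the gap of $E_0$. On one of the gaps $G_{k\pm q}$ we have $N=N(E_0)+\delta$. Let $E_*=E_0+d$ be its edge. Let $\Gamma$ be the minimum of $1$ and of the lengths of the gaps at the points of $\Lambda_*:=\Lambda\cup\{E_*\}$. By \eqref{3.3} and Lemma \ref{l6.4},
\begin{equation}\label{7.4}
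e^{-Cq}\le\Gamma\le d\le C\delta^2,\qquad\kappa(E_*)<\min\kappa(\Lambda).
\end{equation}

{\it Step 2: the barrier.} Put $Y_0=\lfloor(2d)^{-1/\gamma}\rfloor$ and $Y=Y_0+\lceil Mq/\sqrt d\,\rceil$, with a large constant $M$. Define
\[
V^\sharp(x)=\begin{cases}V(x),&|x|\le Y_0,\\2d,&Y_0<|x|<Y,\\ \zeta_\pm,&\pm x=Y,\,Y+1,\\ \min(|x|^{-\gamma},\Gamma/4),&|x|\ge Y+2,\end{cases}
\]
where $\zeta_\pm\in[0,Y^{-2}]$ are chosen below. By \eqref{1.6} and \eqref{7.4},
\begin{equation}\label{7.5}
\|V^\sharp-V\|_*\le C\bigl(Y_0^{1+s-\gamma}+dY^{1+s}\bigr)\le o(1)+C(q^\tau\delta)^{1-s}\to0 .
\end{equation}

On $[x_0,Y]$ we regard the equation at $E_*$ as \eqref{6.1} for the edge $E_0$, with $v=V^\sharp-d$. With this convention \eqref{6.6} holds for all $E\in\Lambda_*$, provided $x_0$ was taken large; we set $h_Y=h_{Y-1}$. Moreover $S(Y_0,Y)\ge Mq$. We continue the $g_E$ as solutions for $V^\sharp$, and we give $g_{E_*}$ the same vector at $x_0$ as $g_{E_0}$.

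For each $E\in\Lambda_*$, Lemma \ref{l6.1}(b), applied at the edge $E$ itself, gives a solution $f_E$ with
\[
|\mathbf f_E(Y+2)|=1,\qquad\sum_{x\ge Y}f_E(x)^2\le e^{Cq}.
\]
For large $q$ we have $Y\le e^{Cq}$. In these two bounds $C$ does not depend on $M$.

The quantity $[f_E;g_E]/|\mathbf g_E(Y)|$ is a polynomial of degree at most two in $\zeta_+$. If its value at zero is small, the two vectors at $Y+1$ are almost parallel, and by \eqref{2.3} its derivative at zero is bounded away from zero. So one of its coefficients is at least $c$ in modulus. The subset of $[0,1]$ where its modulus is below $\varrho$ therefore has length $O(\sqrt\varrho)$. We can thus fix $\zeta_+$ so that its modulus is at least $cY^{-4}$ for every $E\in\Lambda_*$.

Let $f^-$ be the decaying solution with $\xi^+(Y)=0$ and $|\mathbf f^-(Y)|=1$. On $[x_0,Y]$ we have
\[
f_E=af^-+a'g_E/|\mathbf g_E(Y)|,\qquad|a|\ge cY^{-4},\quad|a'|\le Cd^{-1/2},
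\]
while $|\mathbf f^-(Y_0)|\ge ce^{cMq}$. If $M$ is large, the first term at $Y_0$ dominates all the quantities $e^{Cq}$ above. Hence $f_E$ is decaying on $[x_0,Y_0]$, and $\sum_{x\ge Y_0}f_E^2\le Cd^{-1/2}|\mathbf f_E(Y_0)|^2$. It follows that the bound in \eqref{7.2} holds on all of $[x_0,Y_0]$.

We renormalize so that $[f_E;g_E]=1$, and we put $\psi_{E_*}:=\psi_{E_0}=:\psi$. The $f_E$ are bounded at $x_0$ and have uniformly small tails. Every limit point is a square summable solution for $V$ with the same normalization as $\psi_E$. Therefore
\begin{equation}\label{7.6}
f_E\to\psi_E\quad\text{in }\ell^2([x_0,\infty)),\qquad E\in\Lambda_* .
\end{equation}
We choose $\zeta_-$ in the same way. This gives solutions that tend to $\psi_E$ in $\ell^2((-\infty,-x_0])$.

{\it Step 3: the position of the well.} For $E_0$ and $\vartheta=\vartheta_0$, the limit flow \eqref{6.5} has a square integrable solution with $\xi_1(t)=e^{\kappa t}$ for $t\le0$. Here $b=-\cot^2\vartheta_0$ on $[0,\ell]$ and $b=1$ elsewhere. Put
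\[
K_0:=\frac{\int_{\mathbf R}\xi_1^2\,dt}{\int_{-\infty}^0\xi_1^2\,dt},\qquad Q(X):=K_0\sum_{x_0\le x<X}g_{E_0}(x)^2,
\]
where $g_{E_0}$ is the solution for $V$. By Lemmas \ref{l6.2} and \ref{l6.3},
\[
Q(X)\asymp|\mathbf g_{E_0}(X)|^2/h,\qquad Q(X+1)/Q(X)\to1,\qquad\log Q(X)\asymp X^{1-\gamma/2}.
\]
So we can choose $X=X(q)$ such that $Q=Q(X)$ satisfies
\begin{equation}\label{7.7}
d^2Q\,\|\psi\|^2\to9/2 .
\end{equation}
Then $X\to\infty$, and $X$ is bounded by a power of $\log(1/d)$. In particular $2X<Y_0$, and $dX^j\to0$ for every $j$. We insert the well at $X$ in $V^\sharp$.

Write $g=g_{E_0}$ and $g_*=g_{E_*}$. By \eqref{2.3} and \eqref{6.7}, the lines spanned by $\mathbf g_*(x)$ and $\mathbf g(x)$ form an angle $O(d/h)$ on $[x_0,X]$. The one-step transfer matrices differ by $d$. So the ratio of the two vectors changes by a factor $1+O(d/h)$ at each step, and
\[
\mathbf g_*(X)=\mathbf g(X)+o(|\mathbf g(X)|).
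\]

Let $F,F_*$ be the solutions at $E_0,E_*$, with the well, that are square summable at $+\infty$. Normalize them so that $\mathbf F(X)$ and $\mathbf F_*(X)$ are the rotations of $\mathbf g(X)$ and $\mathbf g_*(X)$ through angles $\omega$ and $\omega_*$ in $(-\pi/2,\pi/2]$. By \eqref{6.4} and \eqref{7.1} both angles are $O(h)$. The angle $\omega$ is continuous in $\vartheta$. At the two ends of $\Theta$ it has opposite signs and modulus at least $ch$. Put
\[
\Delta:=dQ/|\mathbf g(X)|^2\asymp d/h=o(h),\qquad p:=-\omega/\Delta .
\]
There is a compact subinterval $\Theta'\subset\Theta$ on which $1/4\le p\le1/2$, with both values attained. By \eqref{7.1}, $\vartheta\to\vartheta_0$ uniformly on $\Theta'$. All the limits below are uniform on $\Theta'$.

Let $\Phi$ equal $0$ for $x<x_0$, $g$ on $[x_0,X)$, and $F$ on $[X,\infty)$. Define $\Phi_*$ likewise. Since $d=o(h^2)$, both have the limit profile $\xi_1$ in the variable $t=h(x-X)$. Lemma \ref{l6.2} applies on bounded intervals of $t$, and \eqref{6.7} and \eqref{7.2} control the tails. Thus
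\begin{equation}\label{7.8}
\|\Phi\|^2\sim Q,\qquad\|\Phi_*-\Phi\|^2=o(Q),\qquad\Phi/\sqrt Q\to0\ \text{ weakly}.
\end{equation}
By \eqref{2.3},
\[
[g_*;g](X)=d\sum_{x<X}\Phi_*\Phi,\qquad[F_*;F](X)=-d\sum_{x\ge X}\Phi_*\Phi .
\]
These identities give the angles between the corresponding vectors. Subtracting them, we find $\omega_*-\omega\sim\Delta$, that is, $\omega_*\sim(1-p)\Delta$.

{\it Step 4: the matching.} On $[x_0,X]$ we have $F=[F;g]f_{E_0}+[f_{E_0};F]g$, and similarly for $F_*$. Here
\[
[F;g]=-|\mathbf g(X)|^2\sin\omega\sim p\,dQ,\qquad[F_*;g_*]\sim-(1-p)\,dQ .
\]
By \eqref{6.7}, both $[f_{E_0};F]$ and $[f_{E_*};F_*]$ equal $1+O(\Delta/h)=1+o(1)$. Since $dQ\to\infty$, the directions of $F$ and $F_*$ at $x_0$ tend to that of $\psi$. Together with \eqref{7.3} and \eqref{7.6}, this allows us to tune. We obtain a continuous $t(\vartheta)\to0$ on $\Theta'$ for which every $E\in\Lambda$ is an eigenvalue.

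Let $\Psi$ be the eigenfunction for $E_0$ that equals $F/[F;g]$ on $x\ge x_0$. Let $l_*$ be the solution at $E_*$ that is square summable at $-\infty$, with $[l_*;g_*](x_0)=1$. Let $\Psi_*$ equal $l_*$ for $x<x_0$ and $F_*/[F_*;g_*]$ for $x\ge x_0$. At $x_0$ the vectors of $l_*$ and $F_*/[F_*;g_*]$ differ by a multiple $\eta_*\mathbf g(x_0)$. Take the Wronskian with $\Psi$ and sum \eqref{2.3} on both sides of $x_0$. This gives
\[
-\eta_*=d\,(\Psi_*,\Psi).
\]
So $\Psi_*$ is an eigenfunction for $E_*$ as soon as it is orthogonal to $\Psi$.

By \eqref{7.6}--\eqref{7.8}, in $\ell^2(\mathbf Z)$,
\[
\Psi=\psi+\frac{\Phi}{p\,dQ}+o(1),\qquad\Psi_*=\psi-\frac{\Phi}{(1-p)\,dQ}+o(1),
\]
and therefore
\[
(\Psi_*,\Psi)=\|\psi\|^2\Bigl(1-\frac2{9p(1-p)}\Bigr)+o(1).
\]
This is continuous in $\vartheta$, negative when $p=1/4$, and positive when $p=1/2$. We choose a zero, and we call the resulting potential $V'$. Then $p\to1/3$, so that $\|\Psi\|^2\to3\|\psi\|^2$ and $\|\Psi_*\|^2\to\frac32\|\psi\|^2$. Both functions tend to $\psi$ pointwise. This gives the two new weights.

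The other weights converge by \eqref{7.3} and \eqref{7.6}. The new pair is admissible by \eqref{7.4}. Finally $\|V'-V\|_*\to0$ by \eqref{7.5}, since the well and the tuning also have norm $o(1)$. \bull

\section{The singular continuous spectrum}
The idea of reaching a singular continuous measure by splitting embedded eigenvalues repeatedly is due to Kiselev \cite{Ki}. He used it for $W=0$ and potentials that are not integrable.

\begin{theorem}\label{t8.1}
Let $h_\theta$ be the almost Mathieu operator with $0<\lambda<1$ and Diophantine $\alpha$. Suppose that $\inf_{q\ge1}q^\tau\dist(q\alpha,\mathbf Z)=0$. Then for every $\theta$ there are real $V$, with $\|V\|_*$ arbitrarily small, such that
\[
\sigma_{\rm sc}(h_\theta+V)=\Sigma .
\]
The same holds on the half line with the Dirichlet boundary condition.
\end{theorem}
\pf Let $J_1,J_2,\dots$ be the open intervals with rational ends that meet $\Sigma$. On each of them $N$ is not constant, so each contains edges of arbitrarily large height. Start with $\Lambda=\emptyset$ and $V=\min(|x|^{-\gamma},\epsilon)$, whose norm tends to zero with $\epsilon$.

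We proceed in rounds. In round $r$ we first add an edge in $J_r$ to $\Lambda$, by Lemmas \ref{l6.4} and \ref{l7.1}. We call it the $r$-th seed. We then apply Lemma \ref{l7.2} once to each point now in $\Lambda$, and we call $E_0$ and $E_*$ the children of $E_0$. At the end of the round we surround the points of $\Lambda$ by disjoint closed intervals, centered at these points, of total length less than $2^{-r}$.

At the $j$-th use of either lemma we take a term of the sequence with three properties. The norm of the change is less than $2^{-j}\epsilon$. Each weight for which the lemma gives a limit is within a factor $e^{2^{-j}}$ of that limit. Each descendant of a point lies in the interior of the interval of that point, and the descendants of the $r$-th seed stay in a fixed compact subinterval of $J_r$ centered at the seed.

The potentials $V_j$ converge in $\|\cdot\|_*$ to a small $V$. Hence $\mu_{V_j}\to\mu_V$ weakly. Fix $r$, and let $m_0>0$ be the initial weight of the $r$-th seed. Let $\mu_j$ be the restriction of $\mu_{V_j}$ to the current descendants of this seed, and let $\mu_\infty$ be a weak limit point of the $\mu_j$. Then $\mu_\infty\le\mu_V$ and $\mu_\infty(J_r)\ge m_0/e$.

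For $r'\ge r$, the measure $\mu_\infty$ is supported in the intervals of round $r'$, and it gives each of them weight at most $e\,m_0(2/3)^{r'-r+1}$. It is therefore singular and has no atoms. So $\sigma_{\rm sc}(h_\theta+V)$ meets every $J_r$. As it is a closed subset of $\Sigma$, it equals $\Sigma$.

On the half line we omit the construction at $-\infty$, and we use the Dirichlet solution in place of the solution that is square summable there. \bull

We collect our results for the almost Mathieu operator in one statement.

\begin{theorem}\label{t8.2}
Let $0<\lambda<1$, let $\alpha$ be Diophantine, let $\theta$ be arbitrary, and let $0\le s<1$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\inf_{q\ge1}q^{(1+s)/(1-s)}\dist(q\alpha,\mathbf Z)>0$.
\item[(ii)] $h_\theta+V$ has no singular continuous spectrum for every real $V$ with $\sum_x(1+|x|)^s|V(x)|<\infty$.
\end{enumerate}
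Moreover, let $\tau_0$ be the infimum of the Diophantine exponents of $\alpha$, and consider the potentials with $|V(x)|\le C(1+|x|)^{-a}$. None of them produces singular continuous spectrum if $a>2\tau_0/(\tau_0+1)$. Some of them have $\sigma_{\rm sc}(h_\theta+V)=\Sigma$ if $1<a<2\tau_0/(\tau_0+1)$.
\end{theorem}
\pf The map $u\mapsto(u(x),u(1-x))$, $x\ge1$, turns $h_\theta+V$ into an operator \eqref{1.3} with $n=2$. The coupling of the two half lines is part of the perturbation at $x=1$. So (i) implies (ii) by Theorem \ref{t5.2}. The converse is Theorem \ref{t8.1}.

For the last two statements note that $1+s=2\tau/(\tau+1)$. In the first case apply Theorem \ref{t5.2} with $\tau>\tau_0$ so close to $\tau_0$ that $1+s<a$. In the second case apply Theorem \ref{t8.1} with $s=a-1$. \bull

\end{document}
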